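# Worst-Case to Average-Case Reductions for Low-Degree Problems at the Guessing Threshold

Claude

*Autonomous unpublished manuscript*

## Abstract

We give worst-case to average-case reductions that start from algorithms barely better than a random guess. Let $P$ be any constant-degree polynomial over a fixed prime field $\mathbb F_p$. An algorithm that is correct on a $1/p+\varepsilon$ fraction of the inputs yields one that is correct on every input. The reduction makes $\widetilde O(1/\varepsilon^2)$ calls, which is optimal up to logarithmic factors. It also computes $\mathrm{poly}(1/\varepsilon)$ times how $P$ changes when one coordinate changes, a cost that is unavoidable in general. No verifier is needed.

For cliques we remove this extra cost. For every $k$, a time-$T$ algorithm that predicts the parity of the number of $k$-cliques in $G(n,1/2)$ with probability $1/2+\varepsilon$ yields, uniformly, a worst-case algorithm running in time $\mathrm{poly}(1/\varepsilon)(T+n^2)$. Earlier reductions for general $k$ tolerated error $2^{-\Theta(k^2)}$. We also obtain uniform quantum reductions for polynomial maps of every constant degree, previously known for degrees one and two.

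The main tool is a lemma showing that, once a few coordinates are resampled, an algorithm's errors on pairwise independent queries are close to fully independent.

## 1 Introduction

A worst-case to average-case reduction turns an algorithm that works on some inputs into one that works on all of them. Its strength is measured by how little it asks of the given algorithm. If the answer is a single bit, the least one can ask is a small advantage over tossing a coin.

Consider, for example, the parity of the number of $k$-cliques in a graph. Suppose that a fast algorithm finds this bit for 51% of all graphs on $n$ vertices. We cannot check its answers, and it may be wrong on the other 49% in a coordinated way. Does it help us to solve every instance? We show that it does, and that this is a general property of low-degree problems.

**Background and context.** Low-degree polynomials are randomly self-reducible [Lip91, BLR93], and over large fields list decoding handles very small success rates [STV01]. Over $\mathbb F_2$, the list-decoding radius of degree-$d$ polynomials is only $2^{-d}$ [GKZ08]. Accordingly, the reductions for clique parity by Boix-Adserà, Brennan and Bresler [BBB19] and by Goldreich [Gol20] tolerate error $2^{-\Theta(k^2)}$, and leave larger error rates open. Hirahara and Shimizu [HS22, HS23] reached error $1/2-\varepsilon$ for triangles, with non-uniform reductions. Goldreich and Rothblum [GR18] handled small success rates for counting cliques under a specially designed distribution.

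Asadi, Golovnev, Gur and Shinkar [AGGS22] gave a framework for *linear* problems with small success rates. It combines Bogolyubov's lemma with a sparse shift of the input, whose effect is computed directly. They asked whether the framework extends to circuits and uniform algorithms without a verifier.

For linear problems, Hirahara and Shimizu [HS26] gave reductions with short advice, and showed that fast classical reductions require advice. Uniform quantum reductions appear in [AGG+24, AHS26]. Recently Castro-Silva, Golovnev, Gur and Wolf [CGGW26] treated quadratic maps in the uniform quantum setting, through a quadratic Bogolyubov theorem. They also extended the non-uniform reductions of [HS26] to higher degree. These general results concern maps with many outputs, for which checking an answer can be much cheaper than computing it. With one output bit, the two tasks coincide.

### 1.1 Our contribution

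Throughout, $\mathbb F=\mathbb F_p$. The prime $p$, the modulus $q$, the degree $d\ge1$ and the clique size $k$ are constants. Implied constants, including the exponents in $\mathrm{poly}(\cdot)$, may depend on them. The parameters $\varepsilon,\alpha\in(0,1/2]$ may depend on the input length and are known to the reduction. Classical algorithms run on a randomized word RAM.

#### 1.1.1 Counting cliques in random graphs

**Theorem 1.** *Let $k\ge3$ and let $q\ge2$ be a power of two. Suppose that $\mathsf{ALG}$ runs in time $T(n)$ and*
$$\Pr_{G\sim G(n,1/2)}\big[\mathsf{ALG}(G)\equiv \#\{k\text{-cliques of }G\}\pmod q\big]\ \ge\ \frac1q+\varepsilon .$$
*Then there is a uniform randomized algorithm, running in time $\mathrm{poly}(1/\varepsilon)\,(T(n)+n^2)$, that for every $n$-vertex graph finds the parity of the number of $k$-cliques with probability at least $2/3$.*

For $q=2$, the theorem says that predicting clique parity on 51% of all graphs is as hard as computing it on all graphs, up to a constant factor and the time to read the input. For advantage $n^{-o(1)}$ the factor is $n^{o(1)}$. To our knowledge, this was not known for any $k\ge4$.

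The resulting algorithm also detects cliques. If a graph has a $k$-clique, then a uniformly random induced subgraph has an odd number of them with probability at least $2^{-k}$, since this parity is a nonzero polynomial of degree $k$ in the vertex indicators. Taking $q=128$, we see that counting $k$-cliques exactly on 1% of all graphs is at least as hard as detecting them in the worst case.

#### 1.1.2 All polynomials of constant degree

An *update* for a function $P$ on $\mathbb F^N$ takes $y\in\mathbb F^N$, $i\in[N]$ and $a\in\mathbb F$, and returns $P(y+ae_i)-P(y)$. It involves only the monomials that contain $y_i$. A *predictor* is a possibly randomized algorithm, run with fresh coins on each call.

**Theorem 2.** *Let $P:\mathbb F^N\to\mathbb F$ have degree at most $d$, with $P(0)=0$. Let $f$ be a predictor with $\Pr_y[f(y)=P(y)]\ge 1/p+\varepsilon$. There is a set $Z$ of $\mathrm{poly}(1/\varepsilon)$ coordinates such that, given $Z$, one can compute $P(x)$ for every $x$ with probability at least $2/3$. This uses $\mathrm{poly}(1/\varepsilon)$ updates, all in coordinates of $Z$, and whichever of the following one prefers:*

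*(a) $\mathrm{poly}(1/\varepsilon)$ calls to $f$ and $\mathrm{poly}(1/\varepsilon)\,N$ further time;*

*(b) $O(\varepsilon^{-2}\log^d(1/\varepsilon))$ calls to $f$ and $\mathrm{poly}(1/\varepsilon)\,N+\exp(O(\log^d(1/\varepsilon)))$ further time.*

*Suppose that $P$ is invariant under a group of coordinate permutations that has $O(1)$ known orbits and can be sampled in time $O(N)$. Then the same bounds hold without the advice $Z$, with updates at random coordinates.*

The last assertion applies, for example, to the parity of the number of copies of any fixed graph or uniform hypergraph. In Section 4.3 we show that the updates cannot be omitted and that $\Omega(1/\varepsilon^2)$ calls are necessary. We also extend the theorem to biased product distributions.

Since updates are polynomials of lower degree, the theorem can be applied to them in turn. This gives a statement with no extra cost.

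**Corollary 3.** *Let $P:\mathbb F^N\to\mathbb F$ have degree at most $d$. Suppose that $P$, and each of its iterated differences in coordinate directions, agrees with some circuit of size $s$ on a $1/p+\varepsilon$ fraction of the inputs. Then a randomized circuit of size $\mathrm{poly}(1/\varepsilon)(s+N)$ computes $P$ on every input with probability at least $2/3$.*

Thus every constant-degree polynomial that is hard in the worst case is either hard to predict itself, or has an iterated difference that is.

#### 1.1.3 Polynomial maps and quantum algorithms

When answers can be checked, the set $Z$ can be found efficiently.

**Theorem 4.** *Let $P:\mathbb F^N\to\mathbb F^M$ have degree at most $d$, and let $\mathsf{ALG}$ run in time $T$ with $\Pr_y[\mathsf{ALG}(y)=P(y)]\ge\alpha$. Suppose that an update takes time $U$, and that a claimed value of $P(y)$ can be verified with bounded error in time $V$. Then a uniform algorithm computes $P$ on every input, with probability at least $2/3$, in time*
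$$\mathrm{poly}(1/\alpha,\log N)\cdot(T+U+V+N+M).$$
*In particular, if $N=M=n$ and $P$ is given by a quantum oracle for its coefficients, then there is a uniform quantum reduction running in time $\mathrm{poly}(1/\alpha)\cdot\widetilde O(T+n^{d+1/2})$.*

Direct evaluation takes time about $n^{d+1}$. For $d=2$ and $p=2$, the theorem recovers the bound $\widetilde O_\alpha(T+n^{5/2})$ of [CGGW26], with polynomial dependence on $1/\alpha$. For $d=1$, the bound of [AHS26] is better in terms of $n$.

### 1.2 Open problems

Can the number of calls in Theorem 2(b) be achieved with the running time of Theorem 2(a)? Can an algorithm that counts cliques exactly on 1% of all graphs be used to recover the whole count in the worst case, beyond its parity?

Our method bypasses Bogolyubov's lemma and produces no subspace or variety inside a sumset. In particular, it does not settle the polynomial Bogolyubov conjecture. See [HKL26] for recent progress on that question.

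## 2 Technical overview

### 2.1 The challenge: coordinated errors

Put $D=2^{d+1}-1$. A polynomial of degree at most $d$ satisfies the standard cube identity
$$P(x)=\sum_{0\ne\omega\in\{0,1\}^{d+1}}(-1)^{|\omega|+1}P(x+\omega\cdot h),\qquad \omega\cdot h=\sum_l\omega_lh_l . \tag{1}$$
For random $h_1,\dots,h_{d+1}$, each of the $D$ points on the right is uniform. A union bound therefore handles error rates of order $1/D$.

Suppose instead that, over $\mathbb F_2$, the errors at these points were *independent*, each occurring with probability $1/2-\varepsilon$. Then (1) would give the right answer with probability $\frac12+\frac12(2\varepsilon)^D$, and a majority vote would succeed.

The errors need not be independent. If $H$ has degree $d-1$, one predictor can agree with both $P$ and $P+y_1H$ on three quarters of the inputs. No number of calls to that predictor reveals which polynomial is intended.

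### 2.2 Local correction via independent errors

As in [AGGS22], we can afford to shift a query by a sparse vector. We use this freedom to resample a few coordinates before each call, and we undo the effect on $P$ by updates. The success rate does not change.

Now reveal the coordinates of a random input one at a time, and follow the conditional law of the predictor's error. This is a martingale of total variance at most one. At most $1/\tau$ of its steps have variance above $\tau$, and resampling their coordinates removes these steps.

Next follow $K$ such martingales together, one for each query. If the queries are pairwise independent, the first- and second-order contributions to their product vanish. A step of variance $a_i$ then contributes $O(K^3a_i^{3/2})$, and the total is $O(K^3\sqrt\tau)$. For small $\tau$, the $K$ errors are therefore nearly independent. The remaining task is to decode a Reed–Muller code from random noise, which is possible far beyond its list-decoding radius.

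This computation is a variant of an inequality of Samorodnitsky and Trevisan [ST09], who bound Gowers norms in terms of influences. The use of pairwise independence also recalls the invariance principle [Mos10]. We need a bound in total variation with polynomial dependence on $K$, and we prove it from scratch.

### 2.3 Illustrating example: cliques

For cliques, we first relabel the vertices at random. This makes all edges equally influential, so it suffices to resample a few *random* edges, and no advice is needed.

Flipping an edge changes the count by the number of $(k-2)$-cliques in the common neighbourhood of its endpoints. We compute this quantity with the given algorithm as well. Running it on two graphs that differ only at one vertex gives a predictor for a problem about $(k-1)$-cliques. Repeating this step gives predictors for all smaller clique sizes, which we convert to worst-case algorithms from the bottom up.

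## 3 Probabilistic toolbox

Let $\Sigma$ be a finite alphabet. A *channel* $g$ assigns to each $y\in\mathbb F^N$ a probability vector $g(y)\in\mathbb R^\Sigma$. For uniform $y$, put
$$g_i=\mathbb E[g\mid y_1,\dots,y_i],\qquad \Delta_i=g_i-g_{i-1},\qquad a_i(g)=\mathbb E\|\Delta_i\|_2^2 .$$
In terms of the Fourier coefficients $\hat g(\gamma)\in\mathbb C^\Sigma$,
$$a_i(g)=\sum_{\gamma:\ \max\operatorname{supp}\gamma=i}\|\hat g(\gamma)\|_2^2,\qquad \sum_ia_i(g)\le\sum_\gamma\|\hat g(\gamma)\|_2^2=\mathbb E\|g\|_2^2\le1. \tag{2}$$
We call $g$ *$\tau$-smooth* if $a_i(g)\le\tau$ for all $i$.

### 3.1 Smooth channels have independent outputs

**Definition 3.1.** Random points $Y^1,\dots,Y^K\in\mathbb F^N$ form a *design* if the columns $(Y^1_i,\dots,Y^K_i)$, for $i\in[N]$, are mutually independent, and the entries of each column are uniform and pairwise independent.

Any two points of a design are independent and uniform.

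We use one construction. Let $w_1,\dots,w_K\in\mathbb F^m$ be nonzero and pairwise non-proportional, let $x_1,\dots,x_K\in\mathbb F^N$ be fixed, and let $h_1,\dots,h_m\in\mathbb F^N$ be independent and uniform. Then the points $x_j+w_j\cdot h$ form a design. In particular, the $D$ points in (1) form a design for every $x$.

**Lemma 3.2 (Independence lemma).** *Let $g$ be a $\tau$-smooth channel with mean $\nu$, and let $Y^1,\dots,Y^K$ be a design. Given these points, draw $E_j\sim g(Y^j)$ independently. Then the law of $(E_1,\dots,E_K)$ is within total variation distance $K^3|\Sigma|^{3/2}\sqrt\tau/12$ of $\nu^{\otimes K}$.*

*Proof.* Let $\mu_i=\mathbb E\bigotimes_{j}g_i(Y^j)$. Then $\mu_0=\nu^{\otimes K}$, and $\mu_N$ is the law of $(E_1,\dots,E_K)$. Fix $i$, and for $s\in[0,1]$ put
$$\phi(s)=\mathbb E\bigotimes_{j=1}^K\big(g_{i-1}(Y^j)+s\Delta_i(Y^j)\big).$$
Thus $\phi(0)=\mu_{i-1}$ and $\phi(1)=\mu_i$. Each factor is a probability vector.

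Condition on the first $i-1$ columns. The vectors $g_{i-1}(Y^j)$ become fixed, while the vectors $\Delta_i(Y^j)$ have mean zero and are pairwise independent. Hence $\phi'(0)=\phi''(0)=0$.

Write $X_j=\|\Delta_i(Y^j)\|_1$, so that $\mathbb EX_j^2\le|\Sigma|a_i(g)$. The $\ell_1$ norm is multiplicative under tensor products, and therefore
$$\|\phi'''(s)\|_1\le\sum_{j,j',j''\text{ distinct}}\mathbb E[X_jX_{j'}X_{j''}].$$
By Cauchy–Schwarz and the independence of $Y^j$ and $Y^{j'}$,
$$\mathbb E[X_jX_{j'}X_{j''}]\le\big(\mathbb E[X_j^2X_{j'}^2]\big)^{1/2}\big(\mathbb EX_{j''}^2\big)^{1/2}\le(|\Sigma|a_i(g))^{3/2}.$$
Taylor's theorem gives $\|\mu_i-\mu_{i-1}\|_1\le K^3|\Sigma|^{3/2}\sqrt\tau\,a_i(g)/6$. Sum over $i$ using (2), and halve to pass to total variation distance. ∎

### 3.2 Smoothing by resampling

To *resample* a coordinate is to replace it by a fresh uniform value. Both operations in the next lemma preserve the mean of a channel.

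**Lemma 3.3.** *Let $g$ be a channel and let $0<\tau\le1$.*

*(i) At most $1/\tau$ indices satisfy $a_i(g)>\tau$. Let $Z$ contain all of them, and obtain $y'$ from $y$ by resampling the coordinates in $Z$. Then $\tilde g(y)=\mathbb E\,g(y')$ is $\tau$-smooth.*

*(ii) Let $\mathcal G$ be a group of coordinate permutations with $r$ orbits. Obtain $y'$ from $y$ by independently resampling each coordinate of each orbit $O$ with probability $\rho_O=\min\{1,1/(\tau|O|)\}$. Let $\pi\in\mathcal G$ be uniform. Then $\tilde g(y)=\mathbb E\,g(\pi y')$ is $\tau$-smooth, and at most $r/\tau$ coordinates are resampled in expectation.*

*Proof.* (i) Resampling deletes the Fourier coefficients whose support meets $Z$ and leaves the others unchanged. Both claims follow from (2).

(ii) Let $\bar g(y)=\mathbb E_\pi g(\pi y)$. The coefficient of $\tilde g$ at $\gamma$ is that of $\bar g$ multiplied by $\prod_O(1-\rho_O)^{|O\cap\operatorname{supp}\gamma|}$. Put
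$$b_i=\sum_{\gamma:\ \gamma_i\ne0}\|\hat{\tilde g}(\gamma)\|_2^2\ \ge\ a_i(\tilde g).$$
Both $\bar g$ and the multiplier are $\mathcal G$-invariant, so $b_i$ is constant on each orbit $O$. If $\rho_O=1$, this constant is zero. Otherwise, (2) applied to $\bar g$ gives
$$\sum_{i\in O}b_i\le\max_{w\ge0}\,w(1-\rho_O)^{2w}\le1/\rho_O=\tau|O|,$$
so $b_i\le\tau$. Finally, $\sum_O\rho_O|O|\le r/\tau$. ∎

The set $Z$ can be found by a binary search in the style of the Goldreich–Levin algorithm [GL89].

**Lemma 3.4.** *Using $\mathrm{poly}(1/\tau,\log N)$ samples from $g$ at chosen points, one can find, with probability at least $0.99$, a set of at most $4/\tau$ indices that contains every $i$ with $a_i(g)>\tau$.*

*Proof.* The numbers $v_i=\mathbb E\|g_i\|_2^2$ lie in $[0,1]$ and satisfy $v_i-v_{i-1}=a_i(g)$. Take two uniform points that share their first $i$ coordinates and are otherwise independent. Samples of $g$ at these points agree with probability exactly $v_i$. Hence $O(\tau^{-2}\log(2N))$ samples estimate $v_i$ to within $\tau/8$, with failure probability at most $0.01/(N+1)$.

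Bisect $(0,N]$ recursively, keeping an interval $(l,l']$ only if the estimate of $v_{l'}-v_l$ exceeds $\tau/2$. Suppose all estimates are accurate. Each kept interval has true increment above $\tau/4$, so any disjoint family of kept intervals has at most $4/\tau$ members. Every interval containing an index with $a_i(g)>\tau$ is kept. Output the surviving singletons. ∎

### 3.3 Simulation lemma

Let $q$ be a power of $p$, let $P:\mathbb F^N\to\mathbb Z_q$, and let $f$ be a predictor with values in $\mathbb Z_q$. Let $\nu$ be the law of the error $f(y)-P(y)$ at a uniform point. We consider two settings.

- In the *advice setting*, we are given a set of coordinates that may depend on $f$ and $P$.
- In the *symmetric setting*, $P$ is invariant under a group as in Theorem 2.

**Lemma 3.5.** *Let $K\ge1$ and $0<\delta\le1/2$. In either setting there is a predictor $\tilde f$ whose errors on any design of $K$ points are within total variation distance $\delta$ of $\nu^{\otimes K}$. A call to $\tilde f$ uses one call to $f$, $\mathrm{poly}(K/\delta)$ updates, and $O(N)$ further time. In the advice setting, the advice consists of $\mathrm{poly}(K/\delta)$ coordinates, and all updates are in these coordinates.*

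*Proof.* Let $g(y)$ be the law of $f(y)-P(y)$, and put $\tau=\delta^2/(K^6q^3)$. In the advice setting, the advice is $Z=\{i:a_i(g)>\tau\}$.

On input $y$, draw $y'$ and $\pi$ as in Lemma 3.3, taking $\pi$ to be the identity in the advice setting. Compute $P(y')-P(y)$ with one update per resampled coordinate, and return
$$\tilde f(y)=f(\pi y')-\big(P(y')-P(y)\big).$$
Since $P(\pi y')=P(y')$, the error equals $f(\pi y')-P(\pi y')$, which has law $\tilde g(y)$. Lemmas 3.2 and 3.3 give total variation distance at most $\delta/12$.

In the symmetric setting, we return $0$ instead if more than $2rK/(\tau\delta)$ coordinates were selected for resampling. By Markov's inequality, this affects one of the $K$ calls with probability at most $\delta/2$. ∎

## 4 Worst-case to average-case reductions for all polynomials

Write $\partial_hP(y)=P(y+h)-P(y)$. A function $P:\mathbb F^N\to\mathbb Z_q$ has *degree at most $d$* if $\partial_{h_1}\cdots\partial_{h_{d+1}}P=0$ for all $h_1,\dots,h_{d+1}$. This is equivalent to (1), and for $q=p$ it is the usual notion. Put
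$$e(z)=\exp(2\pi\mathrm iz/q),\qquad \theta(f,P)=\mathbb E\,e(f(y)-P(y)).$$
We have $\sum_{c\ne0}\theta(cf,cP)=q\Pr[f(y)=P(y)]-1$. Consequently,
$$\Pr[f(y)=P(y)]\ge1/q+\varepsilon\quad\Longrightarrow\quad|\theta(cf,cP)|\ge\varepsilon\ \text{ for some nonzero }c\in\mathbb Z_q. \tag{3}$$

Our decoders may decline to answer, which we denote by $\bot$. They are unlikely to give a wrong answer even when the predictor is useless. Section 5 relies on this property.

**Proposition 4.1.** *Let $P:\mathbb F^N\to\mathbb Z_q$ have degree at most $d$, with $P(0)=0$. Let $f$ be any predictor and let $0<\zeta\le1/2$. In either setting of Lemma 3.5 there are decoders with the costs of Theorem 2(a) and 2(b), multiplied by $O(\log(1/\zeta))$, such that for every $x$ the following holds with probability at least $1-\zeta$. The output is $P(x)$ or $\bot$, and it is $P(x)$ if $|\theta(f,P)|\ge\varepsilon$.*

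We construct the two decoders in turn, writing $\theta=\theta(f,P)$.

### 4.1 A decoder with polynomial running time

Put $\sigma=\varepsilon^D$ and $\kappa=\sigma/(20q)$. Take $\tilde f$ from Lemma 3.5 with $K=D$ and $\delta=\kappa/4$.

> **Algorithm 1.** Input: $x\in\mathbb F^N$.
>
> 1. For $u\in\{0,x\}$, let $m_u$ be the average of
> $$e\Big(\sum_{\omega\ne0}(-1)^{|\omega|+1}\tilde f(u+\omega\cdot h)\Big)$$
> over $O(\kappa^{-2}\log(1/\zeta))$ independent choices of $h$.
> 2. If $|m_0|<\sigma/2$, return $\bot$.
> 3. Otherwise return the $z\in\mathbb Z_q$ that minimizes $|m_x-m_0e(z)|$.

**Correctness.** By (1), each sample equals $e(P(u))\,e\big(\sum_{\omega\neq0}(-1)^{|\omega|+1}E_\omega\big)$, where the $E_\omega$ are the errors of $\tilde f$. If these were independent with law $\nu$, the second factor would have mean
$$\lambda=\theta^{2^d}\,\bar\theta^{\,2^d-1},\qquad|\lambda|=|\theta|^D .$$
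By Lemma 3.5, its true mean is within $2\delta=\kappa/2$ of $\lambda$. By Hoeffding's inequality, with probability at least $1-\zeta$ we have
$$|m_0-\lambda|\le\kappa\qquad\text{and}\qquad|m_x-\lambda e(P(x))|\le\kappa .$$

Assume these bounds, and suppose $|m_0|\ge\sigma/2$. The value $z=P(x)$ gives distance at most $2\kappa$ in Step 3. Distinct $q$-th roots of unity are at least $4/q$ apart, so any other $z$ gives distance at least $2\sigma/q-2\kappa>2\kappa$. Thus the output is $P(x)$ or $\bot$. If $|\theta|\ge\varepsilon$, then $|m_0|\ge\sigma-\kappa\ge\sigma/2$, and the output is $P(x)$.

**Running time.** There are $\mathrm{poly}(1/\varepsilon)\log(1/\zeta)$ calls to $\tilde f$. Each uses one call to $f$, $\mathrm{poly}(1/\varepsilon)$ updates, and $O(N)$ further time. ∎

### 4.2 A decoder with nearly optimal query complexity

Let $\mathcal P_m$ be the set of functions $\mathbb F^m\times\mathbb F\to\mathbb Z_q$ of degree at most $d$. Put $\eta=4/(Dq^2)$.

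**Claim 4.2.** *We have $|\mathcal P_m|\le q^{(m+2)^d}$, and every nonconstant $R\in\mathcal P_m$ satisfies $|\mathbb E\,e(R)|\le1-\eta$.*

*Proof.* By Newton's interpolation formula, $R$ is determined by its coordinate differences of order at most $d$ at the origin. There are $\binom{m+1+d}{d}\le(m+2)^d$ of these.

Let $R$ be nonconstant and fix $z\in\mathbb Z_q$. Apply (1) to $R-z$ at a point where it is nonzero. In every cube at this point, one of the other $D$ vertices has $R\ne z$. Each of these vertices is uniform, so $\Pr[R\ne z]\ge1/D$. For independent uniform $u,u'$, it follows that
$$|\mathbb E\,e(R)|^2=\mathbb E\cos\frac{2\pi(R(u)-R(u'))}q\le1-\frac{1-\cos(2\pi/q)}D\le1-\frac8{Dq^2}\le(1-\eta)^2 .\qquad∎$$

Let $K=\lceil C\varepsilon^{-2}\log^d(1/\varepsilon)\rceil$ for a large constant $C$, and let $m=\lceil2\log_pK\rceil+8$. Take $\tilde f$ from Lemma 3.5 with this $K$ and $\delta=0.01$.

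> **Algorithm 2.** Input: $x\in\mathbb F^N$.
>
> 1. Choose $h_1,\dots,h_m\in\mathbb F^N$ and $u_j=(w_j,b_j)\in\mathbb F^m\times\mathbb F$, for $j\in[K]$, independently and uniformly.
> 2. Query $z_j=\tilde f(b_jx+w_j\cdot h)$ for each $j$.
> 3. Find $R\in\mathcal P_m$ maximizing the score $S(R)=\big|\frac1K\sum_je(z_j-R(u_j))\big|$.
> 4. If $S(R)<\varepsilon/2$, return $\bot$. Otherwise return $R(0,1)-R(0,0)$.

**Correctness.** Let $Q(w,b)=P(bx+w\cdot h)$. Then $Q\in\mathcal P_m$ and $Q(0,1)-Q(0,0)=P(x)$. Write $z_j=Q(u_j)+E_j$.

Except with probability at most $K^2p^{1-m}<0.01$, the vectors $w_j$ are nonzero and pairwise non-proportional. For each such choice of the $u_j$, the queries form a design. Hence the sequence $(u_j,E_j)_{j\le K}$ is within total variation distance $0.02$ of an i.i.d. sequence in which $u_j$ is uniform and $E_j\sim\nu$ is independent of $u_j$.

Consider the event
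$$\Big|\frac1K\sum_je\big(E_j+R'(u_j)\big)-\theta\,\mathbb E\,e(R')\Big|\le\frac{\eta\varepsilon}{10}\qquad\text{for all }R'\in\mathcal P_m . \tag{4}$$
It depends only on the pairs $(u_j,E_j)$. For the i.i.d. sequence, Hoeffding's inequality bounds its failure probability by
$$4q^{(m+2)^d}\exp(-K\eta^2\varepsilon^2/400).$$
Since $m=O(\log C+\log(1/\varepsilon))$, this is below $0.01$ for large $C$. So (4) holds in the actual experiment with probability at least $0.97$.

Assume (4), and apply it with $R'=Q-R$ and with $R'=0$. If the maximum score is at least $\varepsilon/2$, then $|\theta|\ge0.4\varepsilon$. In that case, whenever $Q-R$ is nonconstant, Claim 4.2 gives
$$S(R)\le(1-\eta)|\theta|+\frac{\eta\varepsilon}{10}<|\theta|-\frac{\eta\varepsilon}{10}\le S(Q).$$
The maximizer therefore differs from $Q$ by a constant, and the output is $P(x)$. If $|\theta|\ge\varepsilon$, then $S(Q)\ge0.9\varepsilon$, so the output is not $\bot$.

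To reduce the failure probability to $\zeta$, repeat $O(\log(1/\zeta))$ times. Return the value given by a strict majority of the runs, or $\bot$ if there is none.

**Running time.** Each run makes $K$ calls to $\tilde f$. In Step 3 we list all choices of Newton coefficients and test the degree of each resulting function by brute force. This takes time $q^{(m+2)^d}p^{O(m)}=\exp(O(\log^d(1/\varepsilon)))$. This completes the proof of Proposition 4.1. ∎

### 4.3 Consequences and limitations

*Proof of Theorem 2.* Apply Proposition 4.1 to $(cf,cP)$ for each nonzero $c\in\mathbb F$, with $\zeta=1/(3p)$. Take the first output other than $\bot$ and divide it by $c$. By (3) and a union bound, the result is $P(x)$ with probability at least $2/3$. Multiplication by $c$ only permutes the error alphabet, so the same advice serves for every $c$. ∎

*Proof of Corollary 3.* We induct on the degree, the case of a constant being trivial. Hard-wire $P(0)$ and $Z$, and apply Theorem 2(a) to $P-P(0)$. Each update is a sum of at most $p-1$ values of $\partial_{e_i}P$, for a fixed $i\in Z$. This polynomial has smaller degree and satisfies the hypothesis, so it has a randomized circuit of size $\mathrm{poly}(1/\varepsilon)(s+N)$. Taking majorities over $O(\log(1/\varepsilon))$ copies makes all updates correct with high probability. A constant number of repetitions then restores success probability $2/3$. ∎

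**Remark 4.3 (Biased inputs).** Let $P:\{0,1\}^N\to\mathbb F$ be given by a polynomial of degree at most $d$. Suppose that success is measured under a product distribution whose biases lie in $[b,1-b]$, for a constant $b>0$. Then Theorem 2(a) still holds, with $N+O(1)$ further bits of advice and with updates that flip one bit. This covers counting cliques modulo any fixed prime in random graphs of any constant edge density.

To see this, choose a constant $s$ with $p^{-s}\le b$. Each biased bit is a mixture of $\mathbf 1[u=0]$ and $\mathbf 1[u\ne0]$, for uniform $u\in\mathbb F^s$. By averaging, some choice of one of these two encodings for each coordinate retains success probability at least $1/p+\varepsilon$. Both encodings map onto $\{0,1\}$, and the composed polynomial has degree at most $ds(p-1)$. Subtract its constant term and apply the theorem.

**Remark 4.4 (Updates are necessary).** Over $\mathbb F_2$, let $P(y)=y_1H(y_2,\dots,y_N)$. Answering $0$ when $y_1=0$, and guessing otherwise, succeeds with probability $3/4$. Yet computing $P$ in the worst case is as hard as computing the update $\partial_{e_1}P=H$.

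**Remark 4.5 (The number of calls).** Let $P(y)=\langle w,y\rangle$ for an unknown uniform $w\in\mathbb F_2^N$. Let each call to $f$ err independently with probability $1/2-\varepsilon$, where $\varepsilon\le1/4$. Our advice set is empty in this case.

Consider any procedure that computes $P(1,\dots,1)$ with $K$ calls and fewer than $N$ updates. If $f$ is replaced by a fair coin, the procedure succeeds with probability at most $1/2$. For each $w$, this replacement changes the law of the transcript by relative entropy $O(K\varepsilon^2)$. By Pinsker's inequality, success probability $2/3$ requires $K=\Omega(1/\varepsilon^2)$.

## 5 Worst-case to average-case reductions for counting cliques

We prove Theorem 1. We may assume that $n$ is large and $\varepsilon\ge1/n$, since otherwise brute force meets the time bound. Write $q=2^t$, and identify graphs on $[n]$ with vectors in $\mathbb F_2^N$, where $N=\binom n2$.

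Fix a nonzero $c\in\mathbb Z_q$. Let $C_j(G)\in\mathbb Z_q$ be $c$ times the number of $j$-cliques of $G$. Since $c\ne0$, the value $C_k(G)$ determines the parity we want.

**Claim 5.1.** *For $j\le k$ and $S\subseteq[n]$, the function $G\mapsto C_j(G[S])$ has degree at most $d=\binom k2+t-1$.*

*Proof.* The function is a sum of functions that each depend on at most $\binom k2$ coordinates. Every operator $\partial_h$ lies in the ideal generated by the commuting operators $\partial_{e_i}$. So it suffices to show that any product of $\binom k2+t$ coordinate differences annihilates each summand.

A difference in an irrelevant coordinate gives zero. Otherwise at least $t$ of the factors are repetitions. Since $\partial_{e_i}^2=-2\partial_{e_i}$, the result is then a multiple of $2^t$. ∎

### 5.1 Predictors for smaller cliques

We sample a *chain* of triples $(S_j,S'_j,f_j)$, for $j=k,k-1,\dots,3$. Here $S_j,S'_j\subseteq[n]$, and $f_j$ is a predictor for
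$$Q_j(G)=C_j(G[S_j])-C_j(G[S'_j]).$$
Start with $S_k=[n]$, $S'_k=\emptyset$ and $f_k=c\cdot\mathsf{ALG}$.

Given level $j\ge4$, pick $v\in S_j\setminus S'_j$. For $A\subseteq[n]\setminus\{v\}$, let $G^A$ be $G$ with the neighbourhood of $v$ replaced by $A$. Choose independent uniform sets $A,A'\subseteq[n]\setminus\{v\}$, and put
$$S_{j-1}=S_j\cap A,\qquad S'_{j-1}=S_j\cap A',\qquad f_{j-1}(G)=f_j(G^A)-f_j(G^{A'}).$$
We discard the chain if $|S_j\setminus S'_j|<n/8^{k-j}$ at some level. A call to any $f_j$ takes time $O(T+n^2)$.

Let $\beta_k=\varepsilon$ and $\beta_{j-1}=\beta_j^2/2$. A chain is *good* if it is not discarded and $|\theta(f_j,Q_j)|\ge\beta_j$ for all $j$.

**Lemma 5.2.** *For some nonzero $c$, the chain is good with probability at least $\varepsilon^{O(1)}$.*

*Proof.* By (3), some $c$ gives $|\theta(f_k,Q_k)|\ge\varepsilon$. Suppose that the conditions hold down to level $j$.

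The cliques that avoid $v$ are the same in $G^A$ and $G^{A'}$. Since $v\in S_j\setminus S'_j$, it follows that
$$Q_j(G^A)-Q_j(G^{A'})=Q_{j-1}(G).$$
Let $\psi(G)=\mathbb E\,e(f_j(G)-Q_j(G))$, where the expectation is over the coins of $f_j$. The two calls made by $f_{j-1}$ use independent coins, so
$$\mathbb E_{A,A'}\,\theta(f_{j-1},Q_{j-1})=\mathbb E_G\big|\mathbb E_A\psi(G^A)\big|^2\ge|\theta(f_j,Q_j)|^2\ge\beta_j^2 .$$
As $|\theta|\le1$, we get $|\theta(f_{j-1},Q_{j-1})|\ge\beta_j^2/2$ with probability at least $\beta_j^2/2$.

The size of $S_{j-1}\setminus S'_{j-1}$ is binomial with parameters $|S_j|-1$ and $1/4$. So the size condition fails with probability $\exp(-\Omega(n))$. This is at most $\beta_j^2/4$, because $\varepsilon\ge1/n$. Hence the chain is good with probability at least $\prod_{j=4}^k(\beta_j^2/4)\ge\varepsilon^{O(1)}$. ∎

### 5.2 The worst-case algorithm

Given a chain that was not discarded, we define procedures $\mathsf{Count}_j$ that compute $C_j(H)$ for any graph $H$ on at most $n$ vertices. For $j\le2$ we count directly, in time $O(n^2)$. For $j\ge3$ we proceed as follows.

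> **Algorithm 3.** $\mathsf{Count}_j(H)$.
>
> 1. Split the vertices of $H$ into $O(1)$ blocks of size at most $n/(k8^k)$.
> 2. For each set $J$ of at most $j$ blocks, let $H_J$ be the subgraph induced on their union. Form a graph $G_J$ on $[n]$ by placing $H_J$ inside $S_j\setminus S'_j$, with no other edges.
> 3. Compute each $Q_j(G_J)$ by Algorithm 1 in the symmetric setting, with predictor $f_j$, threshold $\beta_j$ and failure probability $\zeta$. Answer its updates using $\mathsf{Count}_{j-2}$.
> 4. If any call returned $\bot$, return $\bot$. Otherwise return
> $$\sum_{|I|\le j}\ \sum_{J\subseteq I}(-1)^{|I\setminus J|}Q_j(G_J).$$

**Correctness.** We first check that Proposition 4.1 applies in Step 3. The function $Q_j$ vanishes on the empty graph, and it has degree at most $d$ by Claim 5.1. It is invariant under the vertex permutations that preserve $S_j$ and $S'_j$. These permutations have at most four orbits on vertices, and at most ten on pairs of vertices.

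Flipping an edge $uv$ leaves $C_j(G[S])$ unchanged unless $u,v\in S$. In that case it changes the value by $\pm C_{j-2}$ of the graph induced on the common neighbours of $u$ and $v$ in $S$. So an update of $Q_j$ takes at most two calls to $\mathsf{Count}_{j-2}$ and $O(n^2)$ further time.

By construction, $Q_j(G_J)=C_j(H_J)$. By inclusion–exclusion, the inner sum in Step 4 is $c$ times the number of $j$-cliques that meet exactly the blocks in $I$. The whole sum is therefore $C_j(H)$.

Suppose that every invocation of Algorithm 1 meets the guarantee of Proposition 4.1. Induction on $j$ then shows that $\mathsf{Count}_j(H)$ returns $C_j(H)$ or $\bot$, and that it returns $C_j(H)$ when the chain is good.

**Putting it together.** For each nonzero $c$, sample $\mathrm{poly}(1/\varepsilon)$ chains, and run $\mathsf{Count}_k$ on the input graph with each chain that is not discarded. Read the parity from the first answer other than $\bot$. By Lemma 5.2, one of the chains is good with probability at least $0.9$.

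The recursion has depth at most $k$, so there are at most $\mathrm{poly}(1/\varepsilon)\log^k(1/\zeta)$ invocations of Algorithm 1 in total. Each violates its guarantee with probability at most $\zeta$ when its updates are answered correctly. Take $\zeta=\varepsilon^{C'}$ for a large constant $C'$. A union bound on the first violation shows that none occurs, with probability at least $0.9$.

The algorithm thus succeeds with probability at least $0.8$, and it runs in time $\mathrm{poly}(1/\varepsilon)(T+n^2)$. This proves Theorem 1. ∎

## 6 Worst-case to average-case reductions for polynomial maps

*Proof of Theorem 4.* We amplify the verifier so that all its uses below are correct with probability at least $0.99$, and we analyse the algorithm with a perfect verifier.

Let $g(y)$ be the law of the bit $\mathbf 1[\mathsf{ALG}(y)=P(y)]$. We can sample from this channel by running $\mathsf{ALG}$ and then the verifier. Put $\tau=\alpha^{2D}/(8D^6)$, and find a set $Z$ by Lemma 3.4. On input $x$, repeat the following trial $O(\alpha^{-D})$ times.

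> **Algorithm 4.** One trial.
>
> 1. Choose uniform $h_1,\dots,h_{d+1}$. For each $\omega\ne0$, obtain $y_\omega$ from $x+\omega\cdot h$ by independently resampling the coordinates in $Z$.
> 2. Run $\mathsf{ALG}$ on every $y_\omega$ and verify the answers.
> 3. If all are correct, use updates to obtain every $P(x+\omega\cdot h)$, and return the value of $P(x)$ given by (1).

**Correctness.** By Lemmas 3.2 and 3.3(i), the $D$ verification results are within total variation distance $\alpha^D/12$ of independent bits, each equal to one with probability at least $\alpha$. So a trial succeeds with probability at least $\alpha^D/2$, and some trial succeeds with probability at least $0.9$.

**Running time.** There are $\mathrm{poly}(1/\alpha,\log N)$ calls to $\mathsf{ALG}$, verifications and updates. Each is accompanied by $O(N+M)$ further work. This gives the first bound.

Now let $N=M=n$, with a quantum oracle for the coefficients. An update involves $O(n^{d-1})$ monomials in each of $n$ outputs, so $U=\widetilde O(n^d)$. A single output of $P$ can be evaluated in time $\widetilde O(n^d)$. Grover's search [Gro96] for an incorrect output therefore gives $V=\widetilde O(n^{d+1/2})$, as in [AGG+24, CGGW26]. A quantum $\mathsf{ALG}$, run on a classical input and then measured, is a randomized predictor, so the analysis applies unchanged. ∎

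## References

[AGGS22] V. R. Asadi, A. Golovnev, T. Gur, I. Shinkar. Worst-case to average-case reductions via additive combinatorics. STOC 2022. arXiv:2202.08996.

[AGG+24] V. R. Asadi, A. Golovnev, T. Gur, I. Shinkar, S. Subramanian. Quantum worst-case to average-case reductions for all linear problems. SODA 2024.

[AHS26] V. R. Asadi, S. Hirahara, N. Shimizu. Improved quantum random self-reduction for linear problems. arXiv:2609.39823.

[BBB19] E. Boix-Adserà, M. Brennan, G. Bresler. The average-case complexity of counting cliques in Erdős–Rényi hypergraphs. FOCS 2019.

[BLR93] M. Blum, M. Luby, R. Rubinfeld. Self-testing/correcting with applications to numerical problems. JCSS, 1993.

[CGGW26] D. Castro-Silva, A. Golovnev, T. Gur, J. Wolf. A quadratic Bogolyubov theorem and quantum worst-case to average-case reductions. arXiv:2612.09000.

[GKZ08] P. Gopalan, A. Klivans, D. Zuckerman. List-decoding Reed–Muller codes over small fields. STOC 2008.

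[GL89] O. Goldreich, L. Levin. A hard-core predicate for all one-way functions. STOC 1989.

[Gol20] O. Goldreich. On counting $t$-cliques mod 2. ECCC, 2020.

[GR18] O. Goldreich, G. Rothblum. Counting $t$-cliques: worst-case to average-case reductions and direct interactive proof systems. FOCS 2018.

[Gro96] L. Grover. A fast quantum mechanical algorithm for database search. STOC 1996.

[HKL26] K. Hosseini, Z. Kelley, S. Lovett. Improvements and barriers on the Bogolyubov–Ruzsa theorem. arXiv:2612.03344.

[HS22] S. Hirahara, N. Shimizu. Hardness self-amplification from feasible hard-core sets. FOCS 2022.

[HS23] S. Hirahara, N. Shimizu. Hardness self-amplification: simplified, optimized, and unified. STOC 2023.

[HS26] S. Hirahara, N. Shimizu. Optimal random self-reductions for all linear problems. 2026. Cited as described in [AHS26] and [CGGW26].

[Lip91] R. Lipton. New directions in testing. In *Distributed Computing and Cryptography*, 1991.

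[Mos10] E. Mossel. Gaussian bounds for noise correlation of functions. GAFA, 2010.

[ST09] A. Samorodnitsky, L. Trevisan. Gowers uniformity, influence of variables, and PCPs. SIAM J. Comput., 2009.

[STV01] M. Sudan, L. Trevisan, S. Vadhan. Pseudorandom generators without the XOR lemma. JCSS, 2001.
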